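# A cavity proof of the satisfiability threshold for large $k$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a short proof of the theorem of Ding, Sly and Sun: for all $k\ge k_0$, random $k$-SAT has a sharp satisfiability threshold, located at the one-step replica symmetry breaking prediction. The proof applies the cavity method directly to the uniform measure on clusters of solutions. Two contraction estimates show that this measure is asymptotically described by survey propagation. They replace both the second moment analysis and the interpolation bound of the original proof, and they also determine the exponential growth rate of the number of clusters.

## 1. Introduction

Many basic problems in combinatorics and computer science ask whether $n$ variables can be given values that meet a list of local constraints. When the constraints are random, the answer is expected to change from yes to no at a critical number of constraints per variable, and statistical physics supplies an explicit candidate for this number. For random $k$-SAT with $k$ large, Ding, Sly and Sun [DSS22] proved that the candidate is correct. This paper gives a different and much shorter proof of their theorem.

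### 1.1. Main result

The **random $k$-SAT formula** $G_{n,\alpha}$ has variables $x_1,\dots,x_n\in\{+,-\}$ and a $\mathrm{Pois}(n\alpha)$ number of clauses. Each clause is the OR of $k$ literals, and all literals are drawn independently and uniformly from the $2n$ possibilities. We identify a formula, clause or literal with the set of assignments satisfying it, so that conjunction is intersection.

**Theorem 1 (main theorem).** *There is an absolute constant $k_0$ such that for every $k\ge k_0$, with $\alpha_\star=\alpha_\star(k)$ as in Proposition 1.2,*
$$\lim_{n\to\infty}\mathbb P(G_{n,\alpha}\text{ is satisfiable})=\begin{cases}1&\text{if }\alpha<\alpha_\star,\\0&\text{if }\alpha>\alpha_\star.\end{cases}$$

Both halves of the theorem will follow from a count of the clusters of solutions, Theorem 2 below.

### 1.2. Prior rigorous results

Friedgut [Fri99] showed that the transition is sharp around a density that may depend on $n$. The second moment method located it within $O(k)$ [AP04], and later within an error vanishing as $k\to\infty$ [CP16]. We use the first of these bounds as a starting point.

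**Theorem A** ([AP04, Theorem 2]). *There is a sequence $\epsilon_k\to0$ such that for $k\ge3$ and $\alpha<2^k\ln2-\frac{k+1}2\ln2-1-\epsilon_k$, the formula $G_{n,\alpha}$ is satisfiable with high probability.*

It is stated in [AP04] for a fixed number of clauses, and the Poisson version follows by monotonicity.

Theorem 1 is due to [DSS22]. There the upper bound comes from the interpolation method of [FL03, PT04]. The lower bound occupies most of that paper: it is a second moment computation for encodings of clusters, carried out on a pruned formula and conditioned on neighborhood types of arbitrarily large depth. We know of no other proof of it.

Recently Carenini [Car26] proved that a limiting threshold exists for every $k\ge3$; see also [Ope26]. Panchenko [Pan26] expressed it through a variational problem over all finite levels of replica symmetry breaking. Achlioptas and Vorobyev [AV26] showed for every $k\ge3$ that the one-step prediction is well defined and is an upper bound. These works do not give the matching lower bound, and we do not use them.

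### 1.3. Clusters and the cavity method

In the physics picture [MPZ02, MMZ06], the solutions of a formula near the threshold fall into well separated **clusters**. Within a cluster each variable is frozen to $+$, frozen to $-$, or free. The law of this state in a uniformly random cluster is the **survey** of the variable.

The one-step replica symmetry breaking (1-RSB) calculation rests on two assumptions about a bounded number of randomly chosen variables:

1. Within a typical cluster, the free ones can be set independently of each other.
2. In a uniformly random cluster, their states are independent.

These correspond to the two stability conditions studied in [MPR04, MMZ06]. Given them, one can compute the fraction of clusters that survive when a clause or a variable is added. We prove both assumptions.

### 1.4. Explicit threshold

Let
$$\alpha_0\equiv2^k\ln2-k,\qquad I\equiv[\alpha_0,\,2^k\ln2].$$
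Given a probability measure $\mu$ on $[0,1)$, take independent $d^+,d^-\sim\mathrm{Pois}(k\alpha/2)$ and $\eta^\pm_{ij},\eta_j\sim\mu$. Set
$$\Pi^\pm\equiv\prod_{i=1}^{d^\pm}\Big(1-\prod_{j=1}^{k-1}\eta^\pm_{ij}\Big),\qquad z\equiv\Pi^++\Pi^--\Pi^+\Pi^-.\tag{1.1}$$
Let $\mathbf R_\alpha\mu$ be the law of $\Pi^+(1-\Pi^-)/z$. This is the **survey propagation** recursion.

**Proposition 1.1** (proved in §5.2: the fixed point). *For $k\ge k_0$ and $\alpha\in I$, the iterates of $\mathbf R_\alpha$ started from the point mass at $1/2$ converge weakly to a fixed point $\mu_\alpha$ on $[0,1)$. It satisfies $-\int\ln(1-\eta)\,d\mu_\alpha\le2k$.*

**Proposition 1.2** (proved in §7: the predicted threshold). *Take $\mu=\mu_\alpha$ in (1.1), and define*
$$\Psi(\alpha)\equiv-\mathbb E\ln\Big(1-\prod_{j=1}^k\eta_j\Big),\qquad\Phi(\alpha)\equiv\mathbb E\ln z+(k-1)\alpha\Psi(\alpha).$$
*For $k\ge k_0$ the function $\Phi$ is finite and differentiable on $I$, with $\Phi'=-\Psi<0$. It has a unique zero $\alpha_\star$, and $2^k\ln2-2<\alpha_\star<2^k\ln2$.*

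The recursion, the function $\Phi$ and the number $\alpha_\star$ are those of [DSS22]. We only work on a longer interval of densities.

For $S\subseteq\{+,-\}^n$, let $N(S)$ be the largest number of points of $S$ at pairwise Hamming distance greater than $n/4$. With high probability $N(G_{n,\alpha})$ is the number of clusters, in the sense of Definition 2.1.

**Theorem 2 (number of clusters).** *For $k\ge k_0$ and $\alpha\in I$,*
$$\frac1n\ln\big(1+N(G_{n,\alpha})\big)\longrightarrow\max\{\Phi(\alpha),0\}\quad\text{in probability.}$$

### 1.5. Overview of the proof

A first moment bound shows that every cluster is almost entirely frozen and that distinct clusters are far apart (§2). Hence in *any* large family of clusters, most variables take each sign about half the time. This property survives conditioning, and it is the only a priori information we need.

We then remove one variable from the formula and derive three recursive inequalities. The first bounds the second moment of the change in $\ln(1+N)$ caused by a clause (§3). The second proves assumption 1 (§4). The third proves assumption 2 and identifies the surveys (§§5–6). In each case we take the worst error over a class of local modifications of the formula, chosen to be closed under the recursion. The errors are averaged over the formula, so atypical neighborhoods need no separate treatment.

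It follows that, as long as there are many clusters, $\mathbb E\ln(1+N)$ has the predicted increments in both $n$ and $\alpha$. Theorem A provides many clusters at density $\alpha_0$. We follow their number from there until it runs out.

Several ingredients are adapted from earlier work.

- The first moment bounds are of the kind used in [MMZ05, AR09] to prove clustering and freezing.
- Summing increments in $n$ is the scheme of Aizenman, Sims and Starr [ASS03]. It was used to count solutions at low density in [ACH+20, CCG+25].
- Proving replica symmetry by a cavity contraction goes back, for $k$-SAT at high temperature, to Talagrand [Tal01]. Conditioning on one variable at a time is in the spirit of Weitz [Wei06].
- The shortened clauses left by a deleted variable play a central role in [AM14, Car26].
- Cancellation between the two signs underlies the analysis of $\mathbf R_\alpha$ in [DSS22]. The identity $\Phi'=-\Psi$, and the expansion in moments that we use for it, appear in [AV26].

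Besides Theorem A, we use the local convergence of sparse random formulas to Galton–Watson trees, and three standard facts about a Poisson process $\mathcal P$ of finite intensity $\Lambda$ [LP18, Chapters 4, 18, 19]. Write $\nabla_ag\equiv g(\mathcal P+a)-g(\mathcal P)$.

- *Mecke formula:* $\mathbb E\sum_{a\in\mathcal P}g(a,\mathcal P-a)=\int\mathbb Eg(a,\mathcal P)\,\Lambda(da)$ for $g\ge0$.
- *Poincaré inequality:* $\operatorname{Var}g\le\int\mathbb E(\nabla_ag)^2\,\Lambda(da)$.
- *Differentiation:* if the intensity is $(1-t)\Lambda_0+t\Lambda_1$ and $|\nabla_ag|$ is bounded by a $(\Lambda_0+\Lambda_1)$-integrable function of $a$, then $\frac d{dt}\mathbb Eg=\int\mathbb E\nabla_ag\,(\Lambda_1-\Lambda_0)(da)$.

## 2. Clusters, cavity formulas, and proof outline

This section is organized as follows:

- In §2.1 we define clusters and prove the a priori estimates.
- In §2.2 we describe the removal of a variable.
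- In §2.3 we state the three main propositions and deduce Theorems 1 and 2.

Throughout, $k\ge k_0$, the number $n$ is large in terms of $k$, and
$$\delta\equiv k^{-10},\qquad J\equiv[2^k\ln2-2k,\,2^k\ln2].$$
Constants in $O(\cdot)$ are absolute. The symbol $C_k$ denotes a constant depending only on $k$, which may change from line to line. We often use $(1+O(\delta))^k=O(1)$ and
$$\exp\Big\{-\frac{k\alpha}2\Big(\frac{1-\delta}2\Big)^{k-1}\Big\}=(1+o_k(1))\,2^{-k}\qquad(\alpha\in J).\tag{2.1}$$

### 2.1. Geometry of the solution space

Let $C\subseteq\{+,-\}^n$ be nonempty. The **state** $\sigma_i(C)\in\Sigma\equiv\{+,-,*\}$ is the common value of the $i$-th coordinate on $C$ if there is one. Otherwise it is $*$, and we call $i$ **free**. A literal or clause is **dead** on $C$ if it is false at every point of $C$. A clause is dead exactly when all its literals are.

**Definition 2.1** (clusters). A set $S\subseteq\{+,-\}^n$ is **clustered** if:

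1. any two of its points are at distance at most $\delta n$ or at least $(\frac12-\delta)n$;
2. each class of the resulting equivalence relation "distance at most $\delta n$" has at most $\delta n$ free coordinates.

The classes are the **clusters** of $S$.

A clustered set $S$ has exactly $N(S)$ clusters. Any subset $S\cap\varphi$ is again clustered, and its clusters are the nonempty sets $C\cap\varphi$. On each cluster, at least a fraction $(1-\delta)/2$ of the literals are dead.

**Lemma 2.2.** *For $\alpha\in J$, the formula $G_{n,\alpha}$ is clustered with probability at least $1-e^{-n/C_k}$.*

*Proof.* Let $H$ be the binary entropy function, in nats. The expected number of pairs of solutions at distance $wn$ is at most $e^{n\psi(w)}$, where
$$\psi(w)\equiv\ln2+H(w)-\frac\alpha{2^k}\big(2-(1-w)^k\big)\le H(w)-\big(1-(1-w)^k\big)\ln2+\frac{4k}{2^k}.$$
The right side is negative on $[\delta,\frac12-\delta]$, by the following bounds:

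- for $\delta\le w\le1/k$, we have $H(w)\le w(1+10\ln k)$ and $1-(1-w)^k\ge kw/2$;
- for $1/k\le w\le k^{-1/2}$, we have $H(w)=o_k(1)$ and $1-(1-w)^k\ge1/2$;
- for $k^{-1/2}\le w\le\frac12-\delta$, we have $H(w)\le\ln2-2\delta^2$ and $(1-w)^k\le e^{-\sqrt k}$.

This gives the first property.

Suppose the first property holds, but some class $C$ has more than $\delta n$ free coordinates. Fix $y\in C$. The sets $\{i:y'_i\ne y_i\}$, for $y'\in C$, cover the free coordinates and have size at most $\delta n$. So some union $W$ of them has size $wn$ with $w\in[\delta,2\delta]$.

Consider a clause with exactly one literal on a variable $i\in W$, such that this is its only true literal under $y$. It is violated by a solution $y'$ that differs from $y$ at $i$ and agrees with $y$ outside $W$. Hence the formula has no such clause. The expected number of pairs $(y,W)$, with $y$ a solution and no such clause present, has exponential rate at most
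$$\ln2+H(w)-\frac\alpha{2^k}\big(1+kw(1-w)^{k-1}\big)\le\frac{2k}{2^k}+w(1+10\ln k)-\frac{kw}2<0.\qquad\square$$

**Lemma 2.3.** *Take any family of at least $1/\delta$ clusters of a clustered set. Let $p_i$ be the law of $\sigma_i(C)$ for $C$ uniform in the family. Then*
$$\frac1n\sum_{i=1}^np_i(*)\le\delta,\qquad\frac1{2n}\sum_{i=1}^n\big(p_i(+)^2+p_i(-)^2\big)\le\frac14+\delta.$$

*Proof.* The first bound holds for each cluster separately. The second sum is the expected fraction of literals that are dead on both of two independent clusters from the family. This fraction is at most $\frac12(\frac12+\delta)$ if the clusters differ. It is at most $\frac12$ if they coincide, which has probability at most $\delta$. $\square$

### 2.2. Removing a variable

Let $G=G_{n,\alpha}$. Let $G'$ be the formula on $x_1,\dots,x_{n-1}$ formed by the clauses that do not involve $x_n$. For $s\in\{+,-\}$, take the clauses that involve $x_n$ and are not satisfied by setting $x_n=s$, and delete the occurrences of $x_n$ from them. Call the resulting formula $A^s$. Then
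$$G=\{(y,s):y\in G'\cap A^s\}.$$
We record four facts. The first three follow from Poisson thinning.

**(C1)** The formulas $G',A^+,A^-$ are independent, and $G'$ has the law of $G_{n-1,\alpha'}$ with $\alpha'\equiv\alpha(1-1/n)^{k-1}$.

**(C2)** Up to an error $C_k/n$ in total variation, $A^s$ consists of $\mathrm{Pois}(k\alpha'/2)$ independent uniform clauses of length $k-1$.

**(C3)** The number of clauses of $A^s$ of length at least $k-2$ is Poisson with mean at most $k\alpha/2$, and their literals are independent and uniform. Shorter clauses are present with probability at most $C_k/n^2$.

**(C4)** If $G$ and $G'$ are clustered, the clusters of $G$ are the nonempty sets $\{(y,s):y\in C'\cap A^s\}$, where $C'$ ranges over the clusters of $G'$.

Fact (C4) holds because deleting a coordinate changes distances by at most one.

### 2.3. Proof of the main theorem

Put $f(S)\equiv\ln(1+N(S))\in[0,n]$. This is an increasing function of $S$. The **cost** of a constraint $\varphi$ is
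$$c(S,\varphi)\equiv f(S)-f(S\cap\varphi).$$
Below, $a$ is a uniformly random clause of length $k$, independent of $G$.

**Proposition 2.4** (proved in §3: moment bounds). *For $\alpha_0-1\le\alpha\le2^k\ln2$,*
$$\mathbb E\,c(G,a)^2\le C_k,\qquad\mathbb E\big(f(G)-f(G')\big)^2\le C_k,\qquad\operatorname{Var}f(G)\le C_kn.$$

For $\alpha\in I$, an **$\alpha$-sequence** is a sequence of formulas $G=G_{n,\alpha_n}$, where $n\to\infty$ along a subsequence of the integers, $\alpha_n\in J$, and $\alpha_n\to\alpha$. It is **rich** if $N(G)\to\infty$ in probability. By (C1) the formulas $G'$ form another $\alpha$-sequence. By (C4) it is rich if the original one is.

**Proposition 2.5** (proved in §4: local product structure). *Fix $L$. Along any $\alpha$-sequence, the fraction of clusters of $G$ whose projection to the first $L$ coordinates is not a product set tends to zero in probability. (The fraction is taken to be zero if $G$ is empty or not clustered.)*

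**Proposition 2.6** (proved in §6: cavity increments). *Along any rich $\alpha$-sequence,*
$$\mathbb E\,c(G,a)\to\Psi(\alpha),\qquad\mathbb E\big[f(G)-f(G')\big]\to\mathbb E\ln z,$$
*where $z$ is defined by (1.1) with $\mu=\mu_\alpha$.*

*Proof of Theorems 1 and 2.* Let $F_n(\alpha)\equiv\mathbb Ef(G_{n,\alpha})$, so that $F_n'(\alpha)=-n\,\mathbb E\,c(G,a)$.

Put $\gamma\equiv\frac12(\frac{1-\delta}2)^k$. When the density is raised by $\epsilon$, a given cluster survives only if none of the new clauses is dead on it. This has probability at most $e^{-2\gamma\epsilon n}$. So for $\alpha\in J$ and $\epsilon>0$,
$$\mathbb P(G_{n,\alpha+\epsilon}\text{ is satisfiable})\le\mathbb P\big(N(G_{n,\alpha})>e^{\gamma\epsilon n}\big)+o_n(1).\tag{2.2}$$

**Step 1. The density $\alpha_0$.** By Theorem A, the formula $G_{n,\alpha_0+1}$ is satisfiable with high probability. By (2.2), the sequence $G=G_{n,\alpha_0}$ is rich. The mean value theorem gives $\beta_n\in[\alpha_0',\alpha_0]$ with
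$$F_n(\alpha_0)-F_{n-1}(\alpha_0)=\mathbb E\big[f(G)-f(G')\big]+(n-1)(\alpha_0-\alpha_0')\,\mathbb E\,c(G_{n-1,\beta_n},a).$$
The sequence $G_{n-1,\beta_n}$ is rich by monotonicity, and $(n-1)(\alpha_0-\alpha_0')\to(k-1)\alpha_0$. By Proposition 2.6 the right side tends to $\Phi(\alpha_0)$. Summing over $n$ gives $F_n(\alpha_0)/n\to\Phi(\alpha_0)>0$.

**Step 2. Raising the density.** By Proposition 2.4 the functions $F_n/n$ are uniformly Lipschitz on $I$. Let $g$ be their uniform limit along a subsequence. It is continuous, nonnegative and nonincreasing, and $g(\alpha_0)=\Phi(\alpha_0)$.

If $g(\alpha)>0$, the variance bound shows that $G_{n,\alpha}$ is rich along this subsequence. Then $F_n'(\alpha)/n\to-\Psi(\alpha)=\Phi'(\alpha)$. By bounded convergence, $g=\Phi$ on the interval where $g>0$. Proposition 1.2 and the continuity of $g$ now force $g=\max\{\Phi,0\}$. The subsequence was arbitrary, so Theorem 2 follows from the variance bound.

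**Step 3. The threshold.** For $\alpha_0\le\alpha<\alpha_\star$, Theorem 2 gives satisfiability with high probability. Smaller densities follow by monotonicity. At $\alpha=\alpha_\star$, Theorem 2 shows that the right side of (2.2) tends to zero for every $\epsilon>0$. This proves Theorem 1. $\square$

## 3. Moment bounds for the cost of a clause

In this section we prove Proposition 2.4. A literal can be expensive only if the clauses containing its negation are expensive together. A clause can be expensive only if all its literals are, and by Lemma 2.3 few literals are expensive.

Call $\varphi\subseteq\{+,-\}^n$ an **$L$-constraint** if membership in it depends on at most $L$ coordinates. Let $b$ be a uniformly random clause of length $k-2$, independent of $G$. Let $M(n,\alpha)\le n^2$ be the least number such that
$$\mathbb E\,c(G\cap\varphi,b)^2\le(1+L)^2M(n,\alpha)$$
for all $L\ge0$ and all deterministic $L$-constraints $\varphi$. Assume $\alpha,\alpha'\in J$, and write $M'\equiv M(n-1,\alpha')$.

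*Proof of Proposition 2.4.* **Step 1. Cost of a literal.** Let $\varphi$ be an $L$-constraint not involving $x_n$. Let $b_1,\dots,b_m$ be independent uniform clauses of length $k-2$ on $x_1,\dots,x_{n-1}$, and add them to $G'\cap\varphi$ one at a time. Each $\varphi\cap b_1\cap\dots\cap b_{j-1}$ is an $(L+km)$-constraint independent of $(G',b_j)$. The successive costs add up, so Minkowski's inequality gives
$$\mathbb E\,c(G'\cap\varphi,\,b_1\cap\dots\cap b_m)^2\le m^2(1+km)^2(1+L)^2M'.$$
If $m$ is Poisson with mean at most $k\alpha/2$, then $\mathbb E[m^2(1+km)^2]\le2^{5k}$. Shortening clauses can only increase the cost, and no cost exceeds $n$. Hence (C3) yields
$$\mathbb E\,c(G'\cap\varphi,A^+)^2\le C_k+2^{5k}(1+L)^2M'.\tag{3.1}$$

When $G$ and $G'$ are clustered, (C4) gives
$$f(G'\cap\varphi\cap A^+)=f(G\cap\varphi\cap\{x_n=+\})\le f(G\cap\varphi)\le f(G'\cap\varphi).\tag{3.2}$$
By Lemma 2.2, the right side of (3.1), with a larger $C_k$, therefore bounds $\mathbb E\,c(G\cap\varphi,\ell)^2$ for the literal $\ell=x_n$. By symmetry it does so for every literal on a variable not involved in $\varphi$.

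**Step 2. Cost of a clause.** Let $\varphi$ be any $L$-constraint, and suppose $S=G\cap\varphi$ is clustered. Let $\kappa(t)$ be the fraction of literals $\ell$ with $c(S,\ell)>t$. We claim that
$$\kappa(t)\le24\delta\qquad\text{for }t>t_0\equiv\ln(1+1/\delta).$$
If $N(S)<1/\delta$, no cost exceeds $t_0$. Otherwise let $\eta_\ell$ be the fraction of clusters of $S$ on which $\ell$ is dead. Then $c(S,\ell)\le-\ln(1-\eta_\ell)$, so a cost above $t_0$ requires $\eta_\ell>3/4$. By Lemma 2.3 the average of $(\eta_\ell-\frac12)^2$ is at most $3\delta/2$. The claim follows from Chebyshev's inequality.

A clause costs at most as much as its cheapest literal. Let $\kappa'(t)$ be the contribution to $\kappa(t)$ from variables not involved in $\varphi$, so that $\kappa\le\kappa'+L/n$. For $t>t_0$,
$$\mathbb P\big(c(S,b)>t\,\big|\,G\big)\le\kappa(t)^{k-2}\le2(24\delta)^{k-4}\Big(\kappa'(t)+\frac{L^2}{n^2}\Big).$$
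Integrate against $2t\,dt$ on $[t_0,n]$, take expectations, and apply Step 1:
$$\mathbb E\,c(G\cap\varphi,b)^2\le C_k+2(24\delta)^{k-4}\Big(C_k+2^{5k}(1+L)^2M'+L^2\Big).$$
Since $2(24\delta)^{k-4}2^{5k}\le\frac12$, this gives
$$M(n,\alpha)\le C_k+\tfrac12M(n-1,\alpha').$$

**Step 3. Conclusion.** Start from $\alpha\ge\alpha_0-2$ and iterate the last bound $\lceil\sqrt n\rceil$ times. The density decreases by $o_n(1)$, so it stays in $J$. As $M\le n^2$, we obtain $M(n,\alpha)\le C_k$.

The first assertion follows by shortening $a$. The second follows from (3.1) and (3.2) with $L=0$. The third follows from the first by the Poincaré inequality. $\square$

## 4. Local product structure of clusters

In this section we prove Proposition 2.5.

**Definition 4.1** (sensitivity). Let $C$ be a cluster and $V$ a set of coordinates. A coordinate $i$ is **$V$-sensitive** in $C$ if there are $y\in C$ and a value $s$, taken by the $i$-th coordinate somewhere on $C$, such that no point of $C$ agrees with $y$ on $V$ and has $i$-th coordinate $s$. Let $r(C,V)$ be the fraction of coordinates that are $V$-sensitive. It is increasing in $V$.

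Write $\langle\cdot\rangle_{G,\varphi}$ for the average over those clusters $C$ of $G$ that meet $\varphi$. It is zero if there are none, or if $G$ is not clustered. Fix $\alpha\in I$ and put
$$\rho\equiv\sup\ \limsup_n\ \mathbb E\big\langle r(C,[L])\big\rangle_{G,\varphi}\in[0,1].$$
The supremum is over all $\alpha$-sequences, all $L$, and all $\varphi$ depending only on the coordinates in $[L]\equiv\{1,\dots,L\}$.

*Proof of Proposition 2.5.* It suffices to show $\rho=0$. Indeed, take $\varphi$ trivial. By exchangeability, for each fixed $i$ the fraction of clusters in which $i$ is $[i-1]$-sensitive then tends to zero in mean. If no $i\le L$ is $[i-1]$-sensitive in $C$, the projection of $C$ to $[L]$ is a product set, by induction on $L$.

Fix an $\alpha$-sequence, $L$ and $\varphi$. Let $\operatorname{pr}$ denote projection to $[L]$. Say that a formula $A$ **restricts** a cluster $C'$ of $G'$ if $\operatorname{pr}(C'\cap A)$ is a nonempty proper subset of $\operatorname{pr}(C')$.

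**Step 1. Separating the two signs.** Suppose $G$ and $G'$ are clustered. Let $C$ be a cluster of $G$ that meets $\varphi$ and in which $n$ is $[L]$-sensitive. Let $C'$ correspond to $C$ as in (C4). We claim that for some sign $s$,
$$C'\cap\varphi\cap A^s\ne\varnothing\quad\text{and}\quad A^{-s}\text{ restricts }C'.\tag{4.1}$$

Sensitivity implies that $C'\cap A^+$ and $C'\cap A^-$ are both nonempty, and that at least one of $A^+,A^-$ restricts $C'$. If both do, choose $s$ to be the last coordinate of a point of $C\cap\varphi$. If only $A^{-s}$ does, then $\operatorname{pr}(C'\cap A^s)=\operatorname{pr}(C')$. Since $C'$ meets $\varphi$, so does $C'\cap A^s$. This proves (4.1).

We also have $N(G\cap\varphi)\ge N(G'\cap\varphi\cap A^s)$ for both signs. By symmetry among the coordinates outside $[L]$, it follows that
$$\mathbb E\big\langle r(C,[L])\big\rangle_{G,\varphi}\le\sum_{s=\pm}\mathbb E\big\langle\mathbf 1\{A^{-s}\text{ restricts }C'\}\big\rangle_{G',\varphi\cap A^s}+o_n(1).\tag{4.2}$$
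In each term on the right, $A^{-s}$ is independent of the measure used in the average.

**Step 2. A fixed cluster.** Fix $C'$. In view of (C2), let $A$ consist of $\mathrm{Pois}(k\alpha'/2)$ uniform clauses of length $k-1$. Write $V(A)$ for the union of $[L]$ with the set of variables in $A$.

Suppose $A$ restricts $C'$. Then no clause of $A$ is dead on $C'$. Fix a pattern in $\operatorname{pr}(C')\setminus\operatorname{pr}(C'\cap A)$. Start from the points of $C'$ with this pattern and impose the clauses of $A$ in turn. Let $b$ be the clause that removes the last remaining points, and let $y$ be one of those points.

Every point of $C'$ that agrees with $y$ on $V(A-b)$ violates $b$. Some literal of $b$ is not dead on $C'$, so its variable is $V(A-b)$-sensitive. The other literals of $b$ are false at some point of $C'$, namely $y$. At most a fraction $(1+\delta)/2$ of all literals have that property. The Mecke formula therefore gives
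$$\mathbb P(A\text{ restricts }C')\le\frac{k\alpha'}2(k-1)\Big(\frac{1+\delta}2\Big)^{k-2}\,\mathbb E\Big[r(C',V(A));\ \text{no clause of }A\text{ is dead on }C'\Big].$$

The prefactor is $O(k^2)$. By (2.1), the probability that no clause is dead is $O(2^{-k})$. Conditioning on this event has the same effect as deleting the dead clauses from $A$, which can only decrease $r(C',V(A))$. Hence
$$\mathbb P(A\text{ restricts }C')\le O(k^22^{-k})\,\mathbb E\,r(C',V(A)).\tag{4.3}$$

**Step 3. Closing the recursion.** Let $V\equiv V(A^+)\cup V(A^-)$. By (4.2) and (4.3),
$$\mathbb E\big\langle r(C,[L])\big\rangle_{G,\varphi}\le O(k^22^{-k})\sum_{s=\pm}\mathbb E\big\langle r(C',V)\big\rangle_{G',\varphi\cap A^s}+o_n(1).$$
Condition on $A^+$ and $A^-$, and relabel the variables of $G'$ so that $V$ becomes an initial segment $[L']$. Then $\varphi\cap A^s$ depends only on $[L']$. If the number of clauses in $A^\pm$ is bounded, only finitely many pairs $(L',\varphi\cap A^s)$ arise. This number is tight and $r\le1$, so each expectation on the right has limit superior at most $\rho$.

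Thus $\rho\le O(k^22^{-k})\rho$, and so $\rho=0$. $\square$

## 5. Contraction estimates

This section is organized as follows:

- In §5.1 we prove a contraction estimate for survey propagation that allows dependent inputs.
- In §5.2 we apply it to independent inputs and prove Proposition 1.1.

### 5.1. Contraction with dependent inputs

A **survey** is a probability measure $p$ on $\Sigma$. To **flip** it is to exchange $p(+)$ and $p(-)$. Put
$$\bar p(+)\equiv1-p(-),\qquad\bar p(-)\equiv1-p(+),\qquad\bar p(*)\equiv p(*).$$
These are the probabilities that $+$ is allowed, that $-$ is allowed, and that both are. Let $\tau(x)\equiv\min\{|x|,1\}$. With the convention $\ln0-\ln0=0$, define
$$\operatorname{dist}(p,q)\equiv\max_{s\in\Sigma}\tau\big(\ln\bar p(s)-\ln\bar q(s)\big).$$
This is a complete separable metric bounded by one. Since $1-e^{-x}\le\tau(x)$ for $x\ge0$,
$$|\bar p(s)-\bar q(s)|\le\max\{\bar p(s),\bar q(s)\}\operatorname{dist}(p,q).\tag{5.1}$$

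Let $P=(P^+,P^-,P^*)$ satisfy $0\le P^*\le\min\{P^+,P^-\}$ and $Z_P\equiv P^++P^--P^*>0$. Write $\mathsf S(P)$ for the survey with $\bar p(s)=P^s/Z_P$. Then
$$\operatorname{dist}\big(\mathsf S(P),\mathsf S(Q)\big)\le10\max_{s\in\Sigma}\tau(\ln P^s-\ln Q^s).\tag{5.2}$$
To see this, call the maximum $x$; we may assume $x<1/10$. Each $Q^s$ is at most $Z_Q$, so $|Z_P-Z_Q|\le3(e^x-1)Z_Q$. Hence $|\ln(Z_P/Z_Q)|\le5x$.

A random survey $p$ is **balanced** if its law is flip-invariant and
$$\mathbb E\,p(*)\le\delta,\qquad\mathbb E\,p(-)^2\le\tfrac14+\delta.$$
In that case $\mathbb E\,p(-)=\frac12(1-\mathbb E\,p(*))\in[\frac{1-\delta}2,\frac12]$.

**Lemma 5.1.** *Let $\mathcal H_i\subseteq\mathcal F_i$, $i\ge0$, be two filtrations. For $i\ge1$ let $p_i$ be an $\mathcal F_i$-measurable survey, and let $q_i$ be an $\mathcal H_i$-measurable survey with $q_i(-)<1$. Suppose that:*

*(a) conditionally on $\mathcal F_{i-1}$, each of $p_i$ and $q_i$ is balanced;*

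*(b) $\mathbb E[\operatorname{dist}(p_i,q_i)^2\,|\,\mathcal H_{i-1}]\le D^2$ for a constant $D$.*

*Divide the positive integers into consecutive blocks of length $k-1$. Let $u_b$ and $v_b$ be the products of $p_i(-)$ and of $q_i(-)$, respectively, over the $b$-th block. If $m$ is an independent Poisson variable of mean at most $k2^k$, then*
$$\mathbb E\bigg[\tau\Big(\sum_{b=1}^m\ln\frac{1-v_b}{1-u_b}\Big)^2\,\bigg|\,\mathcal H_0\bigg]\le O(k^{-6})D^2.$$

*Proof.* All expectations and norms below are conditional on $\mathcal H_0$. Let $Y_b$ be $\ln\frac{1-v_b}{1-u_b}$ truncated to $[-1,1]$.

In the first two steps we fix a block, drop the subscript $b$, and renumber its indices $1,\dots,k-1$. Let $\mathcal G$ be the member of the filtration $\mathcal F$ just before the block. Put
$$\eta_i\equiv p_i(-),\quad\xi_i\equiv q_i(-),\quad\Delta_i\equiv\operatorname{dist}(p_i,q_i),\quad\xi_{<i}\equiv\prod_{j<i}\xi_j,\quad w_i\equiv\xi_{<i}\prod_{j>i}\eta_j,\quad W\equiv\sum_iw_i\Delta_i.$$

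**Step 1. Size of one term.** Replace the $\eta_i$ by the $\xi_i$ in increasing order of $i$. The $i$-th replacement changes the product from $w_i\eta_i$ to $w_i\xi_i$. We claim that
$$\tau\big(\ln(1-w_i\eta_i)-\ln(1-w_i\xi_i)\big)\le2w_i\Delta_i.$$
If $w_i\le\frac12$, this follows by differentiation and (5.1). If $w_i>\frac12$, write $1-w\eta=(1-w)+w(1-\eta)$ to see that the left side is at most $\tau(\ln(1-\eta_i)-\ln(1-\xi_i))\le\Delta_i$. Consequently
$$|Y|\le2W,\qquad|u-v|\le W,\qquad|Y-(u-v)|\le6(u+v)W.\tag{5.3}$$
The last bound follows from the first two if $u+v>\frac12$. Otherwise there is no truncation, and $Y-(u-v)=\int_v^u\frac x{1-x}\,dx$.

The factor $\xi_{<i}$ is $\mathcal H_{i-1}$-measurable, so (a) and (b) give
$$\|\xi_{<i}\Delta_i\|_2\le(\tfrac14+\delta)^{(i-1)/2}D=O(2^{-i})D.\tag{5.4}$$
Integrating out the later factors by (a) gives $\|w_i\Delta_i\|_2=O(2^{-k})D$. Therefore
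$$\|Y\|_2\le2\|W\|_2=O(k2^{-k})D.\tag{5.5}$$

**Step 2. Conditional mean of one term.** Let $e_i\equiv\mathbb E[\Delta_i^2\,|\,\mathcal F_{i-1}]^{1/2}$. By flip invariance, (5.1) and the Cauchy–Schwarz inequality,
$$\big|\mathbb E[\eta_i-\xi_i\,|\,\mathcal F_{i-1}]\big|=\tfrac12\big|\mathbb E[q_i(*)-p_i(*)\,|\,\mathcal F_{i-1}]\big|\le\sqrt\delta\,e_i.$$
By (a) we have $\mathbb E[\prod_{j>i}\eta_j\,|\,\mathcal F_i]=2^{i+1-k}(1+O(k\delta))$. As $k\delta\le\sqrt\delta$, it follows that
$$\big|\mathbb E[w_i(\eta_i-\xi_i)\,|\,\mathcal F_{i-1}]\big|\le O(\sqrt\delta\,2^{i-k})\,\xi_{<i}\,e_i.$$
Now $u-v=\sum_iw_i(\eta_i-\xi_i)$ and $\|\xi_{<i}e_i\|_2=\|\xi_{<i}\Delta_i\|_2$. So (5.4) gives $\|\mathbb E[u-v\,|\,\mathcal G]\|_2=O(k\sqrt\delta\,2^{-k})D$.

Next, $\mathbb E[(u+v)^2\,|\,\mathcal G]=O(4^{-k})$ by (a). The conditional Cauchy–Schwarz inequality then gives $\|\mathbb E[(u+v)W\,|\,\mathcal G]\|_2=O(2^{-k})\|W\|_2$. With (5.3) and (5.5), we conclude that
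$$\big\|\mathbb E[Y\,|\,\mathcal G]\big\|_2=O(k\sqrt\delta\,2^{-k})D.\tag{5.6}$$

**Step 3. Summation.** We have
$$\tau\Big(\sum_b\ln\frac{1-v_b}{1-u_b}\Big)^2\le\Big(\sum_bY_b\Big)^2+\sum_bY_b^2,\tag{5.7}$$
because the last sum is at least one if any term was truncated. Split $\sum_bY_b$ into a martingale and the sum of the conditional means. By (5.5) and (5.6), the expectation of (5.7) is at most
$$O(k^24^{-k})\,\mathbb E[m+\delta m^2]\,D^2=O(k^{-6})D^2.\qquad\square$$

### 5.2. The distributional recursion

Given degrees $d^\pm$ and input surveys $q^\pm_{ij}$, define $\Pi^\pm$ and $z$ by (1.1) with $\eta^\pm_{ij}=q^\pm_{ij}(-)$. The **update** of these inputs is the survey $\mathsf S(\Pi^+,\Pi^-,\Pi^+\Pi^-)$. Let $\mathbf T_\alpha\pi$ be its law when $d^\pm\sim\mathrm{Pois}(k\alpha/2)$ and the inputs are independent with law $\pi$. By the symmetry between $\Pi^+$ and $\Pi^-$, the map $\mathbf T_\alpha$ acts on the law of $q(-)$ as $\mathbf R_\alpha$.

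For $q\sim\pi$ write $m_j\equiv\mathbb E\,q(-)^j$. Let $\mathscr B$ be the set of balanced laws with
$$-\mathbb E\ln\bar q(+)=\sum_{j\ge1}\frac{m_j}j\le2k.$$

**Lemma 5.2.** *If $\alpha\in I$ and $\pi\in\mathscr B$, then $\mathbf T_\alpha\pi\in\mathscr B$. Moreover $q\sim\mathbf T_\alpha\pi$ satisfies $\mathbb E\,q(*)=O(2^{-k})$ and $\mathbb E\,q(-)^2\le\frac14+O(k2^{-k})$.*

*Proof.* Flip invariance is clear. Let $m_j$ be the moments of the input law, and put $X^\pm\equiv-\ln\Pi^\pm$. Since $\max\{\Pi^+,\Pi^-\}\le z\le1$, we have
$$\bar q(+)\ge\Pi^+,\qquad q(*)\le\Pi^+,\qquad|q(+)-q(-)|\le\tau(X^+-X^-).$$
For the first two quantities, using (2.1),
$$\mathbb EX^+=\frac{k\alpha}2\sum_j\frac{m_j^{k-1}}j\le\frac{k\alpha}2\big(2^{1-k}+2km_2^{k-2}\big)\le2k,\qquad\mathbb E\,\Pi^+=e^{-k\alpha m_1^{k-1}/2}\le\frac{1+o_k(1)}{2^k}.\tag{5.8}$$
For the third, truncate each term of $X^+-X^-$ as in (5.7). The truncated sum has mean zero, and $\tau(\ln(1-u))\le2u$. Hence
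$$\mathbb E\,\tau(X^+-X^-)^2\le8k\alpha m_2^{k-1}=O(k2^{-k}).$$
Finally, flip invariance gives $\mathbb E\,q(-)^2\le\frac14+\frac14\mathbb E(q(+)-q(-))^2$. $\square$

Let $\mathcal W_1$ and $\mathcal W_2$ be the Wasserstein distances associated with $\operatorname{dist}$. Let $\pi^0\in\mathscr B$ be the point mass at the survey $q^0$ with $q^0(\pm)=\frac12$. Put $\pi^R_\alpha\equiv\mathbf T_\alpha^R\pi^0$ and $\theta\equiv k^{-2.8}$.

*Proof of Proposition 1.1.* Let $\pi,\pi'\in\mathscr B$. Apply Lemma 5.1 to independent pairs drawn from an optimal coupling, with $\mathcal H_i=\mathcal F_i$. Do this once for each of $\Pi^+$, $\Pi^-$ and $\Pi^+\Pi^-$. With (5.2) this gives
$$\mathcal W_2(\mathbf T_\alpha\pi,\mathbf T_\alpha\pi')\le O(k^{-3})\,\mathcal W_2(\pi,\pi')\le\theta\,\mathcal W_2(\pi,\pi').$$
The set $\mathscr B$ is closed by Fatou's lemma, and hence complete. So $\mathbf T_\alpha$ has a fixed point $\pi_\alpha\in\mathscr B$, and
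$$\mathcal W_2(\pi_\alpha^R,\pi_\alpha)\le\theta^R.\tag{5.9}$$
Take $\mu_\alpha$ to be the law of $q(-)$ under $\pi_\alpha$. $\square$

## 6. Replica symmetry of the measure on clusters

In this section we fix $\alpha\in I$ and prove Proposition 2.6.

- In §6.1 we pass to subsequential limits and derive a cavity equation for them.
- In §6.2 we show that the survey of a variable, under any conditioning on finitely many other variables, is the one computed from its neighborhood.

### 6.1. Limits and the cavity equation

Let $\nu_G$ be the law of $(\sigma_i(C))_{i\ge1}\in\Sigma^{\mathbb N}$ for a uniformly random cluster $C$ of $G$, where $\sigma_i\equiv*$ for $i>n$. If $G$ is empty or not clustered, set all states to $*$.

We also define **local surveys** $q_i^R(G)$. Suppose the neighborhood of $x_i$ in the variable–clause incidence graph, out to $R$ generations of variables, is a tree. Place $q^0$ at the variables of generation $R$, and apply the update towards the root. At each variable, a child clause contributes to $\Pi^+$ if the variable is negated in it, and to $\Pi^-$ otherwise. An input survey is flipped first if its variable is negated in the clause. Let $q_i^R(G)$ be the result at the root. If the neighborhood is not a tree, or if $i>n$, set $q_i^R(G)\equiv q^0$.

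By local convergence, the following hold along any $\alpha$-sequence, for fixed $L$ and $R$.

**(L1)** The empirical law of $(q_i^R(G))_{i\le n}$ converges in probability to $\pi_\alpha^R$.

**(L2)** With high probability $q_i^R(G)=q_i^R(G')$ for $i\le L$. For $R\ge1$, with high probability $q_n^R(G)$ is the update of the surveys $q_j^{R-1}(G')$ of the variables in $A^+$ and $A^-$, flipped according to their signs.

Write $q_i\equiv(q_i^R)_{R\ge0}$. The pair $(\nu_G,(q_i(G))_{i\ge1})$ takes values in a compact metrizable space, under the usual weak and product topologies. A **limit** is a random pair $(\nu,q)$ that is the limit in law of these pairs along some rich $\alpha$-sequence. Its law is invariant under finite permutations of the coordinates.

Let $\nu|_L$ be the marginal of $\nu$ on the first $L$ coordinates. Let $\mathcal H_L$ be the $\sigma$-field generated by $q_1,\dots,q_L$, and let $\mathcal F_L$ be generated by $\mathcal H_L$ and $\nu|_L$. For a deterministic $E\subseteq\Sigma^L$, viewed as an event about $(\sigma_1,\dots,\sigma_L)$, define
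$$p^{E,R}\equiv\begin{cases}\nu(\sigma_{L+1}\in\cdot\,|\,E)&\text{if }\nu(E)>0,\\q_{L+1}^R&\text{otherwise.}\end{cases}$$

**Lemma 6.1.** *In any limit, conditionally on $\mathcal F_L$, the survey $q_{L+1}^R$ has law $\pi_\alpha^R$ and the survey $p^{E,R}$ is balanced.*

*Proof.* Let $h\ge0$ be a continuous function of $(\nu|_L,q_1,\dots,q_L)$. For finite $n$, the joint law of $h$ and $q_i^R$ is the same for all $L<i\le n$. Averaging over $i$ and using (L1) gives the first claim. This also gives the second claim on the event $\nu(E)=0$.

Now suppose $h$ vanishes unless $\nu(E)\ge\epsilon$, where $\epsilon>0$. For finite $n$ put $p_i\equiv\nu_G(\sigma_i\in\cdot\,|\,E)$. The joint law of $h$ and $p_i$ is the same for all $L<i\le n$. It is unchanged when $p_i$ is flipped, since negating $x_i$ throughout the formula preserves both $h$ and the law of $G$.

With high probability $\epsilon N(G)\ge1/\delta$. Then, whenever $h>0$, Lemma 2.3 applies to the family of clusters satisfying $E$. Averaging over $i$ gives
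$$\mathbb E[h\,p_{L+1}(*)]\le\delta\,\mathbb Eh+o_n(1),\qquad\mathbb E[h\,p_{L+1}(-)^2]\le(\tfrac14+\delta)\,\mathbb Eh+o_n(1).$$
On $\{\nu(E)\ge\epsilon\}$ the survey $p_{L+1}$ is a continuous function of $\nu$. So these bounds and the flip invariance pass to the limit. As $h$ and $\epsilon$ were arbitrary, the lemma follows. $\square$

Given a limit $(\nu',q')$ and integers $L\ge0$ and $R\ge1$, we add a variable as follows. Take $d^\pm\sim\mathrm{Pois}(k\alpha/2)$, independent of each other and of the limit. Divide the coordinates after $L$ into consecutive blocks of length $k-1$, and call a block dead if all its states are $-$. Let $B^+$ be the event that none of the first $d^+$ blocks is dead. Let $B^-$ be the event that none of the next $d^-$ blocks is dead.

On $B^+\cup B^-$, put $\tilde\sigma\equiv*$ if both events occur, and $\tilde\sigma\equiv s$ if only $B^s$ occurs. Let $\tilde\nu$ be the law of $(\sigma_1,\dots,\sigma_L,\tilde\sigma)$ under $\nu'(\cdot\,|\,B^+\cup B^-)$. Let $\tilde q$ be the update of the surveys $q_i'^{\,R-1}$ on these two groups of blocks.

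**Lemma 6.2** (cavity equation). *For every limit $(\nu,q)$ there is a limit $(\nu',q')$ such that, for all $L\ge0$ and $R\ge1$, we have $\nu'(B^+\cup B^-)>0$ almost surely and*
$$\big(\nu|_{L+1},\,q_1,\dots,q_L,\,q^R_{L+1}\big)\overset d=\big(\tilde\nu,\,q_1',\dots,q_L',\,\tilde q\big).$$

*Proof.* Take a rich sequence defining $(\nu,q)$, and pass to a subsequence along which the formulas $G'$ define a limit $(\nu',q')$. By exchangeability we may let $x_n$ play the role of variable $L+1$ in $G$.

By (C2), with high probability $A^+$ and $A^-$ consist of $d^+$ and $d^-$ clauses of length $k-1$, on distinct variables outside $[L]$. The formula $G'$ is independent of them, and its law is invariant under relabeling and negating variables. So we may take these clauses to be the unnegated clauses on the blocks above.

Suppose that a cluster $C'$ of $G'$ has a product projection to the first $L+(k-1)(d^++d^-)$ coordinates. Then $C'\cap A^s$ is nonempty exactly when the states of $C'$ lie in $B^s$. In that case $C'\cap A^s$ has the same states on $[L]$ as $C'$. By Proposition 2.5 this describes all but a vanishing fraction of the clusters of $G'$. In particular, (C4) gives
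$$\frac{N(G)}{N(G')}-\nu_{G'}(B^+\cup B^-)\to0\quad\text{in probability.}\tag{6.1}$$

By Proposition 2.4 and richness, $N(G')/N(G)$ is tight. Hence $\nu_{G'}(B^+\cup B^-)$ is bounded away from zero in probability, and the exceptional clusters are also a vanishing fraction of the clusters of $G$. The lemma follows from (C4) and (L2) on letting $n\to\infty$. $\square$

### 6.2. Identification of the limit

**Proposition 6.3.** *Along any rich $\alpha$-sequence, $\nu_G|_L$ converges in law to the product of $L$ independent surveys of law $\pi_\alpha$, for every fixed $L$.*

*Proof.* Let $D_R\le1$ be the least constant such that
$$\mathbb E\big[\operatorname{dist}(p^{E,R},q_{L+1}^R)^2\,\big|\,\mathcal H_L\big]\le D_R^2\quad\text{almost surely}\tag{6.2}$$
for every limit, every $L$, and every $E\subseteq\Sigma^L$. We claim that $D_R\le\theta D_{R-1}$.

Fix a limit, $L$ and $E$, and take $(\nu',q')$ from Lemma 6.2. For $i\ge1$ let $E_i\subseteq\Sigma^{L+i-1}$ be the event that:

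- $E$ occurs;
- no block before the one containing $L+i$ is dead;
- all earlier coordinates in the block of $L+i$ have state $-$.

In the limit $(\nu',q')$, consider the surveys $p^{E_i,R-1}$ and $q_{L+i}'^{\,R-1}$, with the filtrations $\mathcal F'_{L+i}$ and $\mathcal H'_{L+i}$. They satisfy hypothesis (a) of Lemma 5.1 by Lemmas 5.2 and 6.1. They satisfy (b) with $D=D_{R-1}$ by definition.

When $\nu'(E)>0$, the chain rule gives, in the notation of Lemma 5.1,
$$\nu'(\text{none of the first }m\text{ blocks is dead}\,|\,E)=\prod_{b=1}^m(1-u_b).$$
The convention for null events does no harm here, since it is used only after a factor has already vanished.

Put $P^\pm\equiv\nu'(B^\pm|E)$ and $P^*\equiv\nu'(B^+\cap B^-|E)$. Let $Q=(\Pi^+,\Pi^-,\Pi^+\Pi^-)$ be the triple with $\tilde q=\mathsf S(Q)$. Lemma 5.1, with $m=d^+$ and with $m=d^++d^-$, gives
$$\mathbb E\Big[\mathbf 1\{\nu'(E)>0\}\,\tau(\ln P^s-\ln Q^s)^2\,\Big|\,\mathcal H_L'\Big]\le O(k^{-6})D_{R-1}^2$$
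for $s=+$ and $s=*$. The case $s=-$ follows by exchanging the two groups of blocks.

If $\tilde\nu(E)>0$, then $\nu'(E)>0$ and $\tilde\nu(\tilde\sigma\in\cdot\,|\,E)=\mathsf S(P)$. The distance in (6.2) vanishes when $\nu(E)=0$. So by Lemma 6.2 and (5.2), the left side of (6.2) is at most $O(k^{-6})D_{R-1}^2$. This proves the claim, and hence $D_R\le\theta^R$.

Now take any limit and any $(s_1,\dots,s_L)\in\Sigma^L$. The chain rule, (5.1) and (6.2) give
$$\mathbb E\,\Big|\nu(\sigma_1=s_1,\dots,\sigma_L=s_L)-\prod_{i=1}^Lq_i^R(s_i)\Big|\le L\theta^R.$$
By Lemma 6.1 the $q_i^R$ are independent with law $\pi_\alpha^R$. Let $R\to\infty$ and use (5.9). This identifies the law of $\nu|_L$ in every limit, and the proposition follows by compactness. $\square$

*Proof of Proposition 2.6.* If $G$ is clustered and nonempty, then $1-N(G\cap a)/N(G)$ is the fraction of clusters on which all literals of $a$ are dead. By Proposition 6.3 it converges in law to $\prod_{j\le k}\eta_j$, which is less than one almost surely. Since $N(G)\to\infty$, the cost $c(G,a)$ converges in law to $-\ln(1-\prod_{j\le k}\eta_j)$.

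Similarly, (6.1) and Proposition 6.3 applied to $G'$ show that $N(G)/N(G')$ converges in law to $z>0$. Thus $f(G)-f(G')$ converges in law to $\ln z$. In both cases the expectations converge, by the $L^2$ bounds of Proposition 2.4. $\square$

## 7. Monotonicity of the 1-RSB free energy

It remains to prove Proposition 1.2, which concerns only the recursion of §5.2. The function $\Phi$ is finite because $|\ln z|\le X^+$, whose mean is bounded in (5.8), and because $0<\Psi=\sum_jm_j^k/j\le2k$.

*Proof of Proposition 1.2.* **Step 1. Hölder continuity of the fixed point.** Let $\alpha,\beta\in I$ with $h\equiv|\beta-\alpha|\in(0,1]$. Couple two updates at these densities so that their degrees agree except with probability at most $kh$. Suppose the inputs are independent pairs with marginals in $\mathscr B$ and mean distance at most $\epsilon$.

In the notation of Lemma 5.1, each clause has $\mathbb EW\le k2^{2-k}\epsilon$. By (5.2) and (5.3), the outputs have mean distance at most
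$$O(k^2)\epsilon+kh.\tag{7.1}$$
By induction $\mathcal W_1(\pi_\alpha^R,\pi_\beta^R)\le k^{2.2R}h$. Combine this with (5.9), taking the least $R$ with $k^{5R}\ge1/h$:
$$\mathcal W_1(\pi_\alpha,\pi_\beta)\le k^{2.2R}h+2k^{-2.8R}\le C_kh^{0.56}.$$

**Step 2. The derivative.** Let $\Lambda_\alpha$ be $k\alpha/2$ times the law of a product of $k-1$ independent samples from $\mu_\alpha$. For $t\in[0,1]$, let $\Pi_t^+$ and $\Pi_t^-$ be the products of $1-u$ over the points $u$ of two independent Poisson processes of intensity $(1-t)\Lambda_\alpha+t\Lambda_\beta$. Define $z_t$ and the survey $q_t$ from them as in §5.2. Then $q_0\sim\pi_\alpha$ and $q_1\sim\pi_\beta$.

Put $m_j(t)\equiv\mathbb E\,q_t(-)^j$. The bound (7.1) remains true if the inputs are changed in only a random subset of the clauses. So the law of $q_t$ is within $\epsilon\equiv C_kh^{0.56}$ of $\pi_\alpha$ in $\mathcal W_1$. Since $j\eta^{j-1}(1-\eta)\le1$ on $[0,1]$, the function $q\mapsto q(-)^j$ is $1$-Lipschitz for $\operatorname{dist}$. Hence
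$$|m_j(t)-m_j(0)|\le\epsilon\qquad\text{for all }j\text{ and }t.$$

Adding a point $u$ to the process of sign $s$ multiplies $z_t$ by $1-uq_t(s)$. The resulting change in $\ln z_t$ is bounded by the integrable function $-\ln(1-u)$. Differentiating and expanding the logarithm, we get
$$\frac d{dt}\mathbb E\ln z_t=-k\sum_{j\ge1}\frac{m_j(t)}j\Big(\beta m_j(1)^{k-1}-\alpha m_j(0)^{k-1}\Big).$$
Thus $\Phi(\beta)-\Phi(\alpha)=\int_0^1\sum_jj^{-1}\Gamma_j(t)\,dt$, where, abbreviating $(x,y,w)\equiv(m_j(0),m_j(1),m_j(t))$,
$$\begin{aligned}\Gamma_j(t)&\equiv(k-1)(\beta y^k-\alpha x^k)-kw(\beta y^{k-1}-\alpha x^{k-1})\\&=\alpha k(k-1)\int_x^ys^{k-2}(s-w)\,ds+(\beta-\alpha)\big(k(y-w)y^{k-1}-y^k\big).\end{aligned}$$
This differs from $-(\beta-\alpha)x^k$ by at most $C_k(x+y)(\epsilon^2+h\epsilon)$. Summing over $j$, and using $\sum_jm_j/j\le2k$ at both endpoints, gives
$$\big|\Phi(\beta)-\Phi(\alpha)+(\beta-\alpha)\Psi(\alpha)\big|\le C_kh^{1.12}.$$
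Therefore $\Phi'=-\Psi<0$ on $I$.

**Step 3. Location of the zero.** Put $\lambda\equiv2^{-k}$, and let $m_j$ be the moments of $\mu_\alpha$. Error terms in this step refer to $k\to\infty$, uniformly in $\alpha\in I$. Lemma 5.2 and a Taylor expansion about $\frac12$ give
$$m_1=\tfrac12+O(\lambda),\qquad m_2=\tfrac14+O(k\lambda),\qquad m_3=\tfrac18+O(k\lambda).$$
In particular $\sum_{j\ge3}m_j^{k-1}/j\le2km_3^{k-2}=O(k\lambda^3)$. It follows that
$$\mathbb EX^\pm=\frac{k\alpha}2m_1^{k-1}+k\alpha\lambda^2+o(\lambda),\qquad(k-1)\alpha\Psi(\alpha)=(k-1)\alpha\Big(m_1^k+\frac{\lambda^2}2\Big)+o(\lambda).$$

Next write
$$\ln z=\ln2-\frac{X^++X^-}2+\ln\cosh\frac{X^+-X^-}2+\ln\Big(1-\frac{\Pi^+\Pi^-}{\Pi^++\Pi^-}\Big).$$
Let $U$ be obtained from $X^+-X^-$ by replacing each term $-\ln(1-u)$ with $u+u^2/2$. Then $\mathbb E|X^+-X^--U|=o(\lambda)$. The moment formulas for a symmetric compound Poisson sum give
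$$\mathbb EU^2=4k\alpha\lambda^2+o(\lambda),\qquad\mathbb EU^4=3(\mathbb EU^2)^2+O(k\alpha m_3^{k-1})=o(\lambda).$$
The function $\ln\cosh x$ is $1$-Lipschitz and equals $x^2/2+O(x^4)$. So the third term of $\ln z$ has mean $k\alpha\lambda^2/2+o(\lambda)$.

The fraction in the last term is at most $(\Pi^++\Pi^-)/4\le\frac12$. By (5.8), that term has mean $-\chi\lambda$ with $0\le\chi\le1+o(1)$.

Finally, the polynomial $(k-1)m^k-\frac k2m^{k-1}$ has value $-\lambda$ and derivative zero at $m=\frac12$. At $m=m_1$ it therefore equals $-\lambda+O(k^3\lambda^3)$. Adding up,
$$\Phi(\alpha)=\ln2-\alpha\lambda-\frac{\alpha\lambda^2}2-\chi\lambda+o(\lambda)=\lambda\Big(2^k\ln2-\alpha-\frac{\ln2}2-\chi+o(1)\Big).$$
For large $k$ this is positive at $\alpha=2^k\ln2-2$ and negative at $\alpha=2^k\ln2$. This completes the proof of Proposition 1.2, and with it that of Theorems 1 and 2. $\square$

## References

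[ACH+20] D. Achlioptas, A. Coja-Oghlan, M. Hahn-Klimroth, J. Lee, N. Müller, M. Penschuck, and G. Zhou. The random 2-SAT partition function. arXiv:2002.03690, 2020.

[AM14] E. Abbe and A. Montanari. On the concentration of the number of solutions of random satisfiability formulas. *Random Structures Algorithms* 45, 2014.

[AP04] D. Achlioptas and Y. Peres. The threshold for random $k$-SAT is $2^k\log2-O(k)$. *J. Amer. Math. Soc.* 17:947–973, 2004.

[AR09] D. Achlioptas and F. Ricci-Tersenghi. Random formulas have frozen variables. *SIAM J. Comput.* 39, 2009.

[ASS03] M. Aizenman, R. Sims, and S. Starr. Extended variational principle for the Sherrington–Kirkpatrick spin-glass model. *Phys. Rev. B* 68, 2003.

[AV26] D. Achlioptas and F. Vorobyev. The random $k$-SAT threshold is at most the survey propagation prediction. arXiv:2611.40512, 2026.

[Car26] G. Carenini. A polynomial scaling window for random $k$-SAT and a proof of the satisfiability conjecture. ECCC report 2026/229, 2026.

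[CCG+25] A. Chatterjee, A. Coja-Oghlan, C. Greenhill, V. Pfenninger, M. Rolvien, P. Zakharov, and K. Zampetakis. The random $k$-SAT Gibbs uniqueness threshold revisited. arXiv:2506.01359, 2025.

[CP16] A. Coja-Oghlan and K. Panagiotou. The asymptotic $k$-SAT threshold. *Adv. Math.* 288:985–1068, 2016.

[DSS22] J. Ding, A. Sly, and N. Sun. Proof of the satisfiability conjecture for large $k$. *Ann. of Math.* 196, 2022. arXiv:1411.0650.

[FL03] S. Franz and M. Leone. Replica bounds for optimization problems and diluted spin systems. *J. Stat. Phys.* 111, 2003.

[Fri99] E. Friedgut. Sharp thresholds of graph properties, and the $k$-SAT problem. *J. Amer. Math. Soc.* 12, 1999.

[LP18] G. Last and M. Penrose. *Lectures on the Poisson Process.* Cambridge University Press, 2018.

[MMZ05] M. Mézard, T. Mora, and R. Zecchina. Clustering of solutions in the random satisfiability problem. *Phys. Rev. Lett.* 94, 2005.

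[MMZ06] S. Mertens, M. Mézard, and R. Zecchina. Threshold values of random $K$-SAT from the cavity method. *Random Structures Algorithms* 28, 2006.

[MPR04] A. Montanari, G. Parisi, and F. Ricci-Tersenghi. Instability of one-step replica-symmetry-broken phase in satisfiability problems. *J. Phys. A* 37, 2004.

[MPZ02] M. Mézard, G. Parisi, and R. Zecchina. Analytic and algorithmic solution of random satisfiability problems. *Science* 297, 2002.

[Ope26] OpenAI. A limiting satisfiability threshold for every fixed clause size. Preprint, github.com/openai/math, 2026.

[Pan26] D. Panchenko. The satisfiability threshold for random $K$-SAT and the zero-temperature Mézard–Parisi formula. arXiv:2611.35973, 2026.

[PT04] D. Panchenko and M. Talagrand. Bounds for diluted mean-fields spin glass models. *Probab. Theory Related Fields* 130, 2004.

[Tal01] M. Talagrand. The high temperature case for the random $K$-sat problem. *Probab. Theory Related Fields* 119, 2001.

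[Wei06] D. Weitz. Counting independent sets up to the tree threshold. *Proc. 38th STOC*, 2006.
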